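\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\im}{\operatorname{Im}}

\title[Affine exchanges in genus one and two]{Asymptotic periodicity of affine interval exchanges\\ in genus one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a piecewise affine bijection of the circle whose slopes are positive and not all equal to $1$. Assume that $f$ is continuous or has three affine pieces. We show that $f+\delta\,({\rm mod}\,1)$ is asymptotically periodic for Lebesgue almost every $\delta$. More generally, Ghazouani conjectured that almost every direction is Morse--Smale on any dilation surface that is not a translation surface. We prove this for all surfaces of genus one and for all surfaces of genus two with a single singularity.
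\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$. A bijection $f:\T\to\T$ is an {\it $n$-interval affine exchange} if $\T$ splits into $n$ half-open arcs on each of which $f$ is affine with positive slope. This article concerns the long-term behaviour of the maps
\begin{equation}\label{fdelta}
f_\delta=f+\delta\,({\rm mod}\,1),\quad \delta\in\R.
\end{equation}
If every slope equals $1$, then $f_\delta$ has a periodic orbit only for countably many $\delta$. As soon as one slope differs from $1$, periodic orbits are expected to govern the dynamics for almost every $\delta$.

For homeomorphisms this is a question about rotation numbers. K. Khanin and E. Vul \cite{KV} proved that the rotation number is almost always rational in families of circle homeomorphisms with one break of the derivative, and D. Khmelev \cite{Kh} treated several breaks under additional hypotheses. S. Ghazouani \cite{G2} proved the expected behaviour for almost every piecewise affine homeomorphism with two breaks. The breaks of a piecewise affine homeomorphism compensate one another and may cancel along orbits. For discontinuous maps there is the further obstacle that no rotation number is available.

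As in \cite{NPR}, a map is {\it asymptotically periodic} if each of its $\omega$-limit sets is a periodic orbit. A periodic orbit is {\it hyperbolic} if the product of the slopes along it differs from $1$.

\begin{theorem}\label{circle}
Let $f$ be an $n$-interval affine exchange with some slope different from $1$. Assume that $f$ is continuous or that $n\le 3$. Then, for Lebesgue almost every $\delta\in\R$, the map $f_\delta$ is asymptotically periodic and has at most $2n$ periodic orbits, all of them hyperbolic.
\end{theorem}

No genericity assumption is made on $f$. By Fubini's theorem, the conclusion holds for almost every piecewise affine circle homeomorphism with any given number of pieces.

Theorem \ref{circle} is a special case of a result about surfaces. A {\it dilation surface} $S$ is a closed connected oriented surface obtained from finitely many triangles in $\R^2$ by gluing parallel sides with maps $p\mapsto \lambda p+v$, where $\lambda>0$ and $v\in\R^2$. Let $\Sigma$ be the set of vertices. Adding up the logarithms of the factors $\lambda$ along loops defines the {\it holonomy} $\omega\in H^1(S\setminus\Sigma;\R)$. Its value on a small loop around a vertex is the {\it dilation} at that vertex. The dilations add up to zero, and $\omega\in H^1(S;\R)$ if all of them vanish. Translation surfaces are those with $\omega=0$.

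Each direction of the plane defines a foliation of $S$. A {\it saddle connection} is a leaf joining two vertices, possibly equal. A direction is {\it Morse--Smale} if it has no saddle connection, it has finitely many closed leaves, all with non-zero holonomy, and every half-leaf that does not end at a vertex is closed or spirals onto a closed leaf.

Ghazouani \cite{G1} conjectured that almost every direction is Morse--Smale whenever $\omega\ne0$. Topological genericity of such foliations goes back to I. Liousse \cite{L}, and A. Boulanger, S. Ghazouani and G. Tahar \cite{BGT} showed that the directions with a closed leaf are dense on every dilation surface. The conjecture is known for almost every torus with two singularities \cite{G2}, and A. Boulanger, C. Fougeron and S. Ghazouani \cite{BFG} studied one surface of genus two by means of its large group of affine symmetries. To our knowledge, it was open for tori with more singularities and for every stratum of higher genus, even for almost every surface.

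\begin{theorem}\label{main}
Let $S$ be a dilation surface with $\omega\ne 0$. Assume that either
\begin{itemize}
\item[(i)] $S$ has genus one, or
\item[(ii)] $S$ has genus two and the dilation at every vertex is zero.
\end{itemize}
Then Lebesgue almost every direction on $S$ is Morse--Smale.
\end{theorem}

Condition (ii) holds for every surface of genus two with a single singularity. We do not prove the conjecture in genus at least three, nor in genus two when some vertex has non-zero dilation.

One step of the proof adapts an idea of A. Nogueira, B. Pires and R. Rosales \cite{NPR}, who studied the family \eqref{fdelta} for piecewise affine contractions. Their key observation is that recurrence confined to a Lebesgue null set can involve the discontinuities only for a null set of parameters, so that typically only periodic attractors remain. An affine exchange is onto and has no null attractor. We therefore treat each invariant measure separately. If the Lyapunov exponent is non-zero, there is contraction in one direction of time, and their idea applies directly once the branches are counted as in J. Birman and C. Series \cite{BS}. If the exponent is zero, we show that recurrence carried only by singular measures again occurs for a null set of parameters. In genus two, the point is that a zero exponent confines the cohomology class of the measure to $\omega^\perp$, and the plane $\omega^\perp/\R\omega$ carries a monotone rotation number. It then remains to exclude invariant densities.

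The last two steps use a complex parameter and have no counterpart in \cite{NPR}. The function $\tau$ below is a version of Arnold's complex rotation number (see \cite{BG}). For circle diffeomorphisms, the link between derivatives of the rotation number and invariant densities appears in \cite{T,M}. Twisted holomorphic forms were used for translation flows by G. Forni \cite{F}.

Section \ref{prelim} reduces the problem to invariant measures, and Section \ref{nonzero} treats non-zero exponents in any genus. Sections \ref{forms} and \ref{zero} produce invariant densities, which are excluded in Sections \ref{two} and \ref{one}. Theorems \ref{main} and \ref{circle} are deduced in Sections \ref{pmain} and \ref{pcircle}.

\section{Invariant measures}\label{prelim}

By the {\it direction} $t\in\R$ we mean the foliation by the lines $x+ty={\rm const}$, oriented upwards. Fix a compact interval $J$ containing the direction of no edge. Countably many such intervals cover all but finitely many directions, so it suffices to consider $t\in J$. In statements about the dynamics we discard the countably many directions of saddle connections. Lebesgue measure is written $|\cdot|$.

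Parametrize each edge affinely by $[0,1]$ so that $x+ty$ increases. Let $T=T_t$ send a point of an edge to the next intersection of its leaf with an edge. Off a finite set, $T$ is a bijection of the disjoint union of the edges. It is affine and increasing on finitely many intervals, called {\it pieces}, and its slopes are bounded above and below uniformly in $t\in J$. An endpoint of a piece is a vertex, or its leaf runs into a vertex of the next triangle.

\begin{lemma}\label{length}
There exist $N\ge1$ and $c>0$ with the following property. Develop in the plane a leaf segment with direction in $J$ that crosses $N$ consecutive triangles, keeping the last triangle at its original size. Then the segment has length at least $c$.
\end{lemma}
\begin{proof}
The segment cuts off a corner of each triangle. A line subtends an angle less than $\pi$ at any point off it. Hence, for $N$ large, there are two consecutive triangles whose cut corners lie at opposite ends of their common edge. The segment meets this edge at least halfway from one of these ends. Its part in the corresponding triangle therefore has length comparable to the size of that triangle. The sizes of $N$ consecutive triangles are comparable.
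\end{proof}

\begin{lemma}\label{MS}
Every periodic orbit of $T_t$ is hyperbolic. If $T_t$ has no non-atomic ergodic invariant probability measure, then the direction $t$ is Morse--Smale.
\end{lemma}
\begin{proof}
A periodic one-sided orbit through an endpoint of a piece traces a closed curve through a vertex, of positive length by Lemma \ref{length}. It thus yields a saddle connection, which is excluded. A periodic point with multiplier $1$ lies in a maximal interval of such points, whose endpoints have orbits of this kind. So periodic orbits are hyperbolic, and in particular there are countably many of them.

Assume that there is no non-atomic ergodic invariant measure. Then there is no non-atomic invariant measure at all. Let $p$ have an infinite forward orbit, and let $\nu$ be a limit of its empirical measures. If $\nu$ had no atom, it would be invariant. So $\nu$ has an atom $p'$. The orbit then visits every neighbourhood of $p'$, on a fixed side, with upper frequency bounded below. Two such visits occur within a bounded time, so the one-sided orbit of $p'$ is periodic. By the first paragraph, $p'$ is a hyperbolic periodic point. If it is attracting, the orbit of $p$ converges to its orbit. It cannot be repelling: pulling back arbitrarily late visits by $T^{-1}$ would show that $p$ belongs to the orbit of $p'$. The same argument applies to $T^{-1}$.

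Finally, let $p'$ be attracting with period $k$. Consider the maximal interval around $p'$ whose first $k$ images, starting with itself, lie in pieces. It is attracted by the orbit of $p'$, and the one-sided orbit of its left end meets the left endpoint of a piece. Thus there are no more attracting orbits than pieces. Repelling orbits are counted using $T^{-1}$.
\end{proof}

Let $\mu$ be a non-atomic invariant probability measure of $T_t$. Its {\it exponent} is $\chi(\mu)=\int\log T_t'\,d\mu$. Near each point of $S$, vertices included, there is a continuous function $H$, unique up to a constant, which is constant along leaves and whose transverse increments are given by $\mu$. The increments of $H$ along loops define a class $m(\mu)\in H^1(S;\R)$. We write $a\cdot b$ for the cup product, with $dx\wedge dy$ positive. Norms of functions and forms are computed in the coordinates of the triangles, and $\|\cdot\|$ is the $L^2$ norm.

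\begin{lemma}\label{class}
Let $\mu$ be as above and $m=m(\mu)$.
\begin{itemize}
\item[(i)] $m\ne0$.
\item[(ii)] If $\omega\in H^1(S;\R)$, then $\chi(\mu)=\pm\, m\cdot\omega$.
\item[(iii)] For $\epsilon>0$, the class $m$ contains a closed form $\beta_\epsilon=A_\epsilon(dx+t\,dy)+r_\epsilon$ such that $A_\epsilon\ge0$ is bounded in $L^1$ and, as $\epsilon\to0$,
$$\epsilon\|A_\epsilon\|^2\to0,\qquad \epsilon^{-1}\|r_\epsilon\|^2\to0,\qquad \sup|r_\epsilon|\to0.$$
\item[(iv)] If $\mu'$ is such a measure for a direction $s<t$, then $m(\mu')\cdot m\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Otherwise $H$ is globally defined and $H\circ T=H$. On each edge, $H$ is a distribution function of $\mu$, so it is injective on a set of full measure. By Poincar\'e recurrence almost every point is periodic. This is impossible, since there are countably many periodic points.

(ii) The slope of $T$ in a triangle is the ratio of the transverse widths of the incoming and outgoing edges. Hence $\chi(\mu)$ is the sum, over the edges $e$, of $\mu(e)$ times the logarithm of the gluing factor at $e$, with a fixed sign convention. This is the value of $\omega$ on the cycle dual to $m$.

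(iii) Cover $S$ by finitely many small discs $U_k$, and let $\psi_k$ be a subordinate Lipschitz partition of unity, constant near each vertex. We may assume that each $U_k$ is either planar or centred at a vertex. In the latter case, the leaves through the vertex cut it into planar half-discs. On each disc or half-disc, the local function is $H_k=g(x+ty)$, with $g$ continuous and non-decreasing. Place the origin at the centre, and replace $g$ by its linear interpolation on the mesh $\epsilon\Z$. This gives a Lipschitz function $H_k^\epsilon$ on $U_k$, because the values on the leaves through the centre are unchanged. The form
$$\beta_\epsilon=\sum_k\psi_k\,dH_k^\epsilon+\sum_k(H_k^\epsilon-H_k)\,d\psi_k$$
differs from $dH$ by the differential of the global function $\sum_k\psi_k(H_k^\epsilon-H_k)$. Write the first sum as $A_\epsilon(dx+t\,dy)$ and the second as $r_\epsilon$. Let $\Delta_j$ run over the increments of the functions $g$ on the mesh intervals. Then
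$$\|A_\epsilon\|_{L^1}\le C\sum\Delta_j,\qquad \epsilon\|A_\epsilon\|^2+\epsilon^{-1}\|r_\epsilon\|^2\le C\sum\Delta_j^2,\qquad |r_\epsilon|\le C\max\Delta_j.$$
The sum $\sum\Delta_j$ is bounded, and $\max\Delta_j\to0$ because $\mu$ has no atom.

(iv) By (iii), applied to both measures, $m(\mu')\cdot m=(t-s)\int A'_\epsilon A_\epsilon\,dx\,dy+o(1)$.
\end{proof}

\section{Measures with non-zero exponent}\label{nonzero}

In this section the genus is arbitrary.

\begin{theorem}\label{thin}
The set of $t\in J$ for which $T_t$ has a non-atomic ergodic invariant probability measure with non-zero exponent has Hausdorff dimension zero.
\end{theorem}
\begin{proof}
Reversing the orientation of the leaves if necessary, it suffices to fix $\kappa>0$ and treat measures $\mu$ with $\chi(\mu)<-2\kappa$. A $\mu$-typical point $p$ is recurrent, is not periodic, never meets an endpoint of a piece, and satisfies $(T^n)'(p)\le e^{-2\kappa n}$ for large $n$.

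We claim that, for infinitely many $n$, the point $T^n(p)$ is within $e^{-\kappa n}$ of an endpoint of a piece. Otherwise, every iterate of a small interval $I$ centred at $p$ lies in a piece, and the lengths of these iterates tend to zero. By recurrence, some $T^n$ maps $I$ into itself as a contraction. Then $p$ is both recurrent and attracted by a periodic orbit, so it is periodic. This contradiction proves the claim.

For such a large $n$, develop the $n+1$ triangles that the leaf of $p$ crosses first, keeping the last one at its original size. The edge containing $p$ has length $O(e^{-2\kappa n})$. The developed leaf meets this edge and passes within $O(e^{-\kappa n})$ of a vertex of the last triangle. By Lemma \ref{length}, the distance between the edge and the vertex is bounded below. So $t$ lies in an interval of length $O(e^{-\kappa n})$ that is determined by the sequence of edges crossed and by the choice of the vertex.

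The leaf segment is an embedded arc. Its sequence of edges is determined by the number of times it cuts each corner of each triangle, together with the edges containing its two ends and the ranks of these ends among the intersection points. Indeed, disjointness forces the way in which the corner arcs are joined (compare \cite{BS}). Hence there are $O(n^C)$ sequences for all $t\in J$ together, with $C$ depending only on $S$. The set in question lies in the upper limit of unions of $O(n^C)$ intervals of length $O(e^{-\kappa n})$, so it has dimension zero.
\end{proof}

\section{Complex directions}\label{forms}

Let $\HH$ be the upper half-plane. For $z\in\HH$, the functions $x+zy$ are holomorphic charts on $S\setminus\Sigma$. The vertices are punctures for this structure, so we obtain a compact Riemann surface $X_z$. The identity is quasiconformal between any two of these surfaces. Thus the space of square integrable $1$-forms does not depend on $z$.

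Let $u\in\R$. A family $\theta$ of $L^2$ forms on the triangles is {\it $u$-closed} if the following holds for every gluing map $\gamma$, with factor $\lambda$: the form equal to $\theta$ on the first triangle and to $\lambda^{iu}\gamma^*\theta$ on the adjacent one is closed in the sense of distributions. For $u=0$ these are the closed $L^2$ forms on $S$. If $\omega\in H^1(S;\R)$, they are the closed $L^2$ forms with values in a flat unitary line bundle $L_u$ over $S$, with holonomy $e^{\pm iu\omega}$. The vertices play no role here, since points have zero capacity.

We define a Hilbert space $Z$ of forms and a quotient $W$ of $Z$ in three cases.
\begin{itemize}
\item[(A)] The genus is one, $Z$ consists of the closed forms, and $W=H^1(S;\C)$.
\item[(B)] The genus is two, and a non-zero class $\eta\in H^1(S;\R)$ is given. The space $Z$ consists of the closed forms whose class lies in $\eta^\perp=\{a\in H^1(S;\C):a\cdot\eta=0\}$, and $W=\eta^\perp/\C\eta$.
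\item[(C)] The genus is two, $\omega\in H^1(S;\R)$, and $L_u$ is non-trivial. The space $Z$ consists of the $u$-closed forms, and $W=H^1(S;L_u)$.
\end{itemize}
In each case $W$ has dimension two, and $Q(\theta,\theta')=\frac i2\int\theta\wedge\overline{\theta'}$ descends to a Hermitian form of signature $(1,1)$ on $W$. In case (C) this follows from the Hodge decomposition and the Riemann--Roch theorem. A basis $a,b$ of $W$ is {\it standard} if
$$Q(a+\tau b,a+\tau' b)=(\tau-\overline{\tau'})/2i\quad\textrm{for all }\tau,\tau'\in\C.$$
Every non-zero vector $a$ with $Q(a,a)=0$ belongs to a standard basis. In cases (A) and (B), real classes with $a\cdot b=1$ form one.

For $z\in\HH\cup\R$, let $N_z$ be the space of $L^2$ functions $F$ on the disjoint union of the triangles such that $F\,(dx+z\,dy)\in Z$. The {\it class} $[F]$ is the image of this form in $W$. Direct computation gives
\begin{equation}\label{green}
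Q([F],[G])=\frac{z-\overline w}{2i}\,\langle F,G\rangle\quad\textrm{for } F\in N_z,\ G\in N_w.
\end{equation}
For real $t\in J$, the form $F\,(dx+t\,dy)$ is $u$-closed exactly when $F$ is constant along the leaves in each triangle and $F=\lambda^{1+iu}F\circ\gamma$ on glued edges. For $u=0$, this says that $F$ is an invariant transverse density.

\begin{lemma}\label{line}
For $z\in\HH$, the space $N_z$ is a line. Given a standard basis, it contains a unique $F_z$ with class of the form $a+\tau(z)b$. The maps $z\mapsto F_z$ and $\tau:\HH\to\HH$ are holomorphic, and $\|F_z\|^2=\im\tau(z)/\im z$.
\end{lemma}
\begin{proof}
The elements of $N_z$ correspond to the forms in $Z$ that are holomorphic on $X_z$. These form a line in cases (A) and (C). They also do in case (B), because a non-zero real class cannot be orthogonal to all holomorphic forms.

This line is the kernel of the operator $Z\to L^2$ given by $A\,dx+B\,dy\mapsto B-zA$, which records the $(0,1)$-part on $X_z$. The operator is onto. Indeed, by the Hodge decomposition every $(0,1)$-form is the $(0,1)$-part of a closed form, and in case (B) we add a holomorphic form to land in $Z$. The kernels of a holomorphic family of surjective operators vary holomorphically. By \eqref{green}, $Q$ is positive on the class of a non-zero element of $N_z$. This gives the normalization, the inequality $\im\tau>0$ and the formula for the norm.
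\end{proof}

\begin{lemma}\label{limit}
For all $t\in J$ outside a countable set, the following holds. For every non-zero $G\in N_t$, suitable elements of $N_z$ converge to $G$ in $L^2$ as $z\to t$ non-tangentially.
\end{lemma}
\begin{proof}
By \eqref{green}, an element of $N_t$ with zero class is orthogonal to $N_s$ for every real $s\ne t$. As $L^2$ is separable, the class map is injective on $N_t$ for all but countably many $t$. Fix such a $t$.

The class $a=[G]$ is non-zero and $Q(a,a)=0$. Complete it to a standard basis. Then \eqref{green} gives $\langle F_z,G\rangle=\tau(z)/(z-t)$. The Cauchy--Schwarz inequality and Lemma \ref{line} yield
$$|\tau(z)|\le\|G\|^2\,|z-t|^2/\im z.$$
So, as $z\to t$ non-tangentially, $\tau(z)\to0$ and $F_z$ stays bounded. Every weak limit of $F_z$ lies in $N_t$ and has class $a$, hence equals $G$. It follows that $\tau(z)/(z-t)\to\|G\|^2$. Therefore $\|F_z\|^2=\im\tau(z)/\im z\to\|G\|^2$, and the convergence is strong.
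\end{proof}

We use two classical facts (see \cite{CL}). By Fatou's theorem, $\tau$ has a finite non-tangential limit $\tau^*(t)$ at almost every $t$. By the Lusin--Privalov theorem, a meromorphic function on $\HH$ with non-tangential limit $0$ on a set of positive measure vanishes identically.

Let $P_z$ denote harmonic measure on $\R$ seen from $z$. For an open set $O\subset\R$ we have L\"owner's inequality
\begin{equation}\label{lowner}
P_z\{t:\tau^*(t)\in O\}\le P_{\tau(z)}(O)\le\frac{|O|}{\pi\im\tau(z)}.
\end{equation}
Indeed, $z\mapsto P_{\tau(z)}(O)$ is a non-negative bounded harmonic function with boundary value $1$ on the set on the left.

\section{Existence of invariant densities}\label{zero}

Throughout this section we are in case (A) or (B). Let $E$ be the set of $t\in J$ for which $T_t$ has a non-atomic invariant probability measure $\mu_t$. In case (B) we also require that $m(\mu_t)\in\eta^\perp\setminus\R\eta$. We choose one such measure for each $t\in E$; the choice need not be measurable. By Lemma \ref{class}, the image of $m(\mu_t)$ in $W$ is a non-zero real vector. Fix a real standard basis. Unless this vector is a multiple of $b$, write it as $c(t)(a+\rho(t)b)$.

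\begin{lemma}\label{boundary}
For almost every $t\in E$ at which $\rho(t)$ is defined, $\tau^*(t)=\rho(t)$. Consequently, there exists $C$ such that $\{t\in E:\rho(t)\in O\}$ has outer measure at most $C|O|$ for every open set $O\subset\R$.
\end{lemma}
\begin{proof}
Let $z=t+i\epsilon$, and let $\beta_\epsilon$ be given by Lemma \ref{class}. Integrating $F_z\,(dx+z\,dy)\wedge\beta_\epsilon$ over $S$, we get
$$|c(t)|\,|\tau(z)-\rho(t)|\le C\|F_z\|\left(\epsilon\|A_\epsilon\|+\|r_\epsilon\|\right)=o(1)\sqrt{\im\tau(z)}.$$
Since $\im\tau(z)\le|\tau(z)-\rho(t)|$, it follows that $\tau(t+i\epsilon)\to\rho(t)$. The second claim is \eqref{lowner} with $z=i$.
\end{proof}

\begin{theorem}\label{density}
For almost every $t\in E$, we have $N_t\ne\{0\}$.
\end{theorem}
\begin{proof}
Using also the basis $b,-a$, we may restrict attention to a subset $E'\subset E$ on which $\rho$ is defined and $c$ has constant sign. For $s<t$ in $E'$, Lemma \ref{class} gives
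$$c(s)c(t)\left(\rho(t)-\rho(s)\right)=m(\mu_s)\cdot m(\mu_t)\ge0.$$
Thus $\rho$ is non-decreasing on $E'$, and it extends to a monotone function on the convex hull of $E'$. Almost every $t\in E'$ is a point of differentiability of this extension and a point of outer density of $E'$, and satisfies $\tau^*(t)=\rho(t)$. Fix such a $t$.

For small $\epsilon$, the set $\rho\left(E'\cap(t-\epsilon,t+\epsilon)\right)$ lies in an open interval $O$ of length at most $C\epsilon$. Since $P_{t+i\epsilon}(t-\epsilon,t+\epsilon)=\frac12$, Lemma \ref{boundary} and the density property give $P_{t+i\epsilon}\{\tau^*\in O\}\ge\frac14$. By \eqref{lowner}, $\im\tau(t+i\epsilon)\le 4C\epsilon/\pi$. By Lemma \ref{line}, the functions $F_{t+i\epsilon}$ are bounded in $L^2$. A weak limit of them belongs to $N_t$ and has the non-zero class $a+\rho(t)b$.
\end{proof}

\section{Invariant densities in genus two}\label{two}

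\begin{theorem}\label{nodensity2}
Let $S$ have genus two and $0\ne\omega\in H^1(S;\R)$. In case {\rm (B)}, for any $\eta$, the set of $t\in J$ with $N_t\ne\{0\}$ is null.
\end{theorem}
\begin{proof}
Assume that this set has positive outer measure, and choose a non-zero $G_t\in N_t$ for each of its points. Let $F_z^0$ be given by Lemma \ref{line} in case (B). Fix $u$ such that $L_u$ is non-trivial, and let $F_z^{u}$ and $F_z^{-u}$ be given by the same lemma in case (C), for $u$ and $-u$.

Set $G_t^{\pm u}=G_t|G_t|^{\pm iu}$, with value $0$ where $G_t=0$. These functions are square integrable and constant along leaves. The gluing rule $G_t=\lambda\, G_t\circ\gamma$ implies that $G_t^{\pm u}=\lambda^{1\pm iu}G_t^{\pm u}\circ\gamma$. Thus they belong to the spaces $N_t$ of case (C) for $\pm u$. Moreover,
$$G_t^{u}\,G_t^{-u}=G_t^2.$$

Consider the holomorphic $L^1$-valued functions $\Phi(z)=F_z^uF_z^{-u}$ and $\Psi(z)=(F_z^0)^2$. They vanish for no $z$. By Lemma \ref{limit}, for all but countably many of our $t$, suitable multiples of both $\Phi(z)$ and $\Psi(z)$ converge in $L^1$ to $G_t^2$ as $z\to t$ non-tangentially. Among the indicator functions of squares with rational corners inside the triangles, choose $\varphi$ such that $\int\varphi\, G_t^2\ne0$ for a set of $t$ of positive outer measure. For every bounded function $\psi$, the meromorphic function
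$$z\longmapsto\frac{\int\psi\,\Phi(z)}{\int\varphi\,\Phi(z)}-\frac{\int\psi\,\Psi(z)}{\int\varphi\,\Psi(z)}$$
has non-tangential limit $0$ on that set, up to countably many points. The points where it has limit $0$ form a measurable set, so it vanishes identically by the Lusin--Privalov theorem. Hence $\Phi(z)$ and $\Psi(z)$ are proportional outside a discrete set of $z$, and by continuity for all $z\in\HH$.

Now take $z=i$ and write $\theta^u=F_i^u\,(dx+i\,dy)$. We have shown that $\theta^u\theta^{-u}$ is a multiple of the holomorphic quadratic differential $(\theta^0)^2$ on $X_i$. So the divisor of $\theta^u$ is bounded by twice that of $\theta^0$, which leaves finitely many possibilities as $u$ varies.

If $\theta^u$ and $\theta^v$ have the same divisor, their ratio is a nowhere vanishing holomorphic section of $L_{u-v}$. By the maximum principle its modulus is constant, so the section is flat and $L_{u-v}$ is trivial. Since $\omega\ne0$, the values of $u$ with $L_u$ trivial form a countable subgroup of $\R$. We have covered its complement by finitely many of its cosets, which is absurd.
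\end{proof}

\section{Invariant densities in genus one}\label{one}

A holomorphic form on a torus has no zeros, so the previous argument gives no information there. We show instead that the breaks of the return map typically do not cancel. Here $E$ and $N_t$ refer to case (A).

\begin{theorem}\label{nodensity1}
Let $S$ have genus one, and assume that the dilation $r$ at some vertex $p_1$ is non-zero. Then the set of $t\in E$ with $N_t\ne\{0\}$ is null.
\end{theorem}

All vertices of a torus have angle $2\pi$, so leaves can be continued through them. Let $t_0\in E$. This direction has a recurrent leaf that is not closed. Hence it has no closed leaf, and there is a simple closed polygonal curve $\Gamma$, avoiding $\Sigma$, that is transverse to it and meets every leaf. The last two properties persist for $t$ in a compact interval $J'$ around $t_0$. It suffices to prove the theorem for $t$ in a compact interval $J''$ in the interior of $J'$.

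Identify $\Gamma$ with $\T$, affinely on each side. The return map $g_t$ is a piecewise affine homeomorphism, and the total variation of $\log g_t'$ is bounded by a constant $V$. For a suitable orientation of $\Gamma$ and some $c>0$, its lifts satisfy
$$c(s-t)\le g_s-g_t\le c^{-1}(s-t)\quad\textrm{for } t<s \textrm{ in } J'.$$

Call the vertices of $S$ and the corners of $\Gamma$ {\it marked points}, and discard the countably many directions in which a leaf joins two of them. For a marked point $p$, let $p^+(t)$ be the first point of $\Gamma$ on the leaf starting at $p$, which is $p$ itself for a corner. Let $p^-(t)=g_t^{-1}(p^+(t))$. Then $p^+$ is non-decreasing in $t$ and $p^-$ is non-increasing. The breaks of $g_t$ are among the points $p^-(t)$ and the corners. At $p_1^-(t)$, the function $\log g_t'$ jumps by $\pm r$.

For $t\in E\cap J'$, the rotation number $\alpha$ of $g_t$ is irrational. With a suitable integral basis $a,b$, we have $\rho(t)=\pm\alpha$. Let $q_n$ be the denominators of the convergents of $\alpha$, and let $\vartheta_n$ be the distance from $q_n\alpha$ to $\Z$. By Denjoy's theorem and inequality \cite[Chapter VI]{H}, the map $g_t$ is conjugate to a rotation and $|\log(g_t^{q_n})'|\le V$. Let $\nu_t$ be its invariant probability measure, and let $d_t$ be the distance on $\Gamma$ measured by $\nu_t$. Set $\xi=(1+e^{-V})^{-1}<1$.

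\begin{lemma}\label{near}
There exist $C,N_0$ and sets $D_k\subset J'$ with at most $Ck$ points, for $k\ge1$, with the following property. Let $t\in E\cap J''$, $q_j\le k<q_{j+1}$ and $N\ge N_0$. If two marked points $p,\tilde p$ satisfy
$$d_t\left(g_t^k(p^+(t)),\tilde p^-(t)\right)\le\vartheta_{j+2N},$$
then $t$ is within $C\xi^N/k^2$ of $D_k$.
\end{lemma}
\begin{proof}
On lifts, $s\mapsto g_s^k(p^+(s))-\tilde p^-(s)$ is continuous and strictly increasing, and its total increase on $J'$ is $O(k)$. Let $D_k$ be the set of $s$ where it is an integer for some pair $p,\tilde p$.

Write $x_i=g_t^i(p^+(t))$. By symmetry, assume that $\tilde p^-(t)$ lies to the right of $x_k$. Let $\ell(v)$ be the length of the interval with left end $x_k$ and $\nu_t$-measure $v$. One of the maps $g_t^{\pm q_n}$ sends this interval, for $v=\vartheta_n$, onto the adjacent interval of the same measure on its right. Denjoy's inequality gives $\ell(\vartheta_n)\le\xi\,\ell(2\vartheta_n)$. As $2\vartheta_{n+2}\le\vartheta_n$, we obtain $\ell(\vartheta_{j+2N})\le\xi^N\ell(\vartheta_j)$.

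Let $I_i$ be the interval with left end $x_i$ and measure $\vartheta_j$. We have just shown that $\tilde p^-(t)$ is within $\xi^N|I_k|$ of $x_k$. The intervals $I_0,\dots,I_k$ have disjoint interiors. Hence, for $i\le k$, the derivative of $g_t^i$ varies on $I_0$ by a factor at most $e^V$. Moreover $\sum_{i=1}^k|I_i|^{-1}\ge k^2$, by the Cauchy--Schwarz inequality.

For $s=t+\sigma\in J'$ with $\sigma>0$, put $y_i=g_t^{-i}\left(g_s^i(p^+(s))\right)$ on lifts. This sequence is increasing and $y_0\ge x_0$. If $y_k\in I_0$, then $y_i-y_{i-1}\ge c\sigma e^{-V}|I_0|/|I_i|$ for $1\le i\le k$. Whether or not $y_k\in I_0$, it follows that
$$g_s^k(p^+(s))-x_k\ge\min\{1,\,c e^{-2V}\sigma k^2\}\,|I_k|.$$
Take $\sigma=c^{-1}e^{2V}\xi^N/k^2$, which keeps $s$ in $J'$ if $N_0$ is large. Then $g_s^k(p^+(s))\ge\tilde p^-(t)\ge\tilde p^-(s)$, so $D_k$ meets $[t,s]$.
\end{proof}

\begin{lemma}\label{separated}
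For almost every $t\in E\cap J''$, there exist $\zeta>0$ and infinitely many $n$ such that
\begin{equation}\label{sep}
d_t\left(g_t^k(p^+(t)),\tilde p^-(t)\right)\ge\zeta/q_n
\end{equation}
for all $1\le k<q_n$ and all marked points $p,\tilde p$.
\end{lemma}
\begin{proof}
Fix $\epsilon>0$. Let $K$ be a large power of $2$, and put $K_i=2^{-i}K$ for the integers $i\le\log_2K$. Given $L\ge2$, say that $\alpha$ is {\it regular} if each interval $(K_i,L(1+|i|)^2K_i]$ contains a denominator $q_n$. If this fails at $i$, then $q\alpha$ is at distance less than $(L(1+|i|)^2K_i)^{-1}$ from $\Z$ for some $1\le q\le K_i$. So the irregular $\alpha$ in a bounded range lie in an open set of measure $O(1/L)$. By Lemma \ref{boundary}, we may choose $L$, independently of $K$, so that the corresponding $t\in E\cap J''$ have outer measure less than $\epsilon$.

Let $\alpha$ be regular, and let $n$ be the largest index with $q_n\le K$. For $i\ge0$, the interval $(K_i,K]$ contains at least
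$$n_i=\Big\lfloor\, i\,\big/\,\big\lceil\log_2\left(L(1+i)^2\right)\big\rceil\Big\rfloor$$
denominators. Let $M\ge N_0$. Suppose that the distance in \eqref{sep} is at most $\vartheta_{n+2M}$ for some $k<q_n$, say with $K_{i+1}<k\le K_i$. Then Lemma \ref{near} applies with $N=M+\lfloor n_i/2\rfloor$. The parameters $t$ for which this happens therefore lie in a set of measure at most
$$\sum_{i\ge0}\ \sum_{K_{i+1}<k\le K_i}Ck\cdot\frac{2C\,\xi^{M+\lfloor n_i/2\rfloor}}{k^2}\le C'\xi^M\sum_{i\ge0}\xi^{\lfloor n_i/2\rfloor}.$$
The last series converges, since $n_i$ grows like $i/\log i$. Choose $M$, independently of $K$, so that this bound is less than $\epsilon$.

Regularity also bounds $K/q_n$ and $q_{n+2M+1}/K$ in terms of $L$ and $M$ alone. Hence
$$\vartheta_{n+2M}>\frac1{2q_{n+2M+1}}\ge\frac{\zeta}{q_n}$$
for some $\zeta=\zeta(L,M)>0$. Thus, for each large $K$, inequality \eqref{sep} holds at the corresponding $n$ for all $t$ outside a measurable set of measure less than $2\epsilon$. The lower limit of these sets has measure at most $2\epsilon$, and $\epsilon$ is arbitrary.
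\end{proof}

\begin{proof}[Proof of Theorem \ref{nodensity1}]
Let $t$ satisfy the conclusion of Lemma \ref{separated}, with $\zeta<\frac14$, and suppose that $0\ne F\in N_t$. Then $|F|$ induces an invariant density on $\Gamma$. By unique ergodicity, $\nu_t$ has a density $h$. Therefore
$$\log(g_t^{q_n})'=\log h-\log h\circ g_t^{q_n}\quad \nu_t\textrm{-almost everywhere}.$$
Since $g_t$ is conjugate to a rotation and $\vartheta_n\to0$, the right side tends to $0$ in $\nu_t$-measure.

The left side is a step function. It jumps by $\pm r$ at each of the points $g_t^{-i}(p_1^-(t))$, $0\le i<q_n$, and these points are more than $1/(2q_n)$ apart for $d_t$. Let $n$ be large and satisfy \eqref{sep}. Then no other jump is at distance less than $\zeta/q_n$ from any of them. (The finitely many distances between distinct points $p^\pm(t)$, which \eqref{sep} does not cover, are positive and do not depend on $n$.) On one side of each of these points, the function has modulus at least $|r|/2$ on an interval of measure $\zeta/q_n$. This gives a set of measure at least $\zeta$ for infinitely many $n$, a contradiction.
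\end{proof}

\section{Proof of Theorem \ref{main}}\label{pmain}

Let $E_0$ be the set of $t\in J$ for which $T_t$ has a non-atomic ergodic invariant probability measure $\mu_t$ with zero exponent. By Lemma \ref{MS} and Theorem \ref{thin}, it suffices to show that $E_0$ is null.

Assume that $S$ has genus one. If some vertex has non-zero dilation, the claim follows from Theorems \ref{density} and \ref{nodensity1}. Otherwise $0\ne\omega\in H^1(S;\R)$, and Lemma \ref{class} shows that $m(\mu_t)$ is a non-zero multiple of $\omega$ for every $t\in E_0$. Choose the basis with $a=\omega$. Then $\rho=0$ on $E_0$, which is null by Lemma \ref{boundary}.

Now assume (ii). By Lemma \ref{class}, $m(\mu_t)$ is non-zero and lies in $\omega^\perp$ for every $t\in E_0$. Fix a real class $\omega'\in\omega^\perp\setminus\R\omega$. If $m(\mu_t)\notin\R\omega$, then $t$ belongs to the set $E$ of case (B) with $\eta=\omega$. If $m(\mu_t)\in\R\omega$, then $t$ belongs to the set $E$ of case (B) with $\eta=\omega'$. Both sets are null, by Theorems \ref{density} and \ref{nodensity2}. \hfill$\square$

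\section{Proof of Theorem \ref{circle}}\label{pcircle}

Take the cylinder $\T\times[0,1]$, and glue $(x,1)$ to $(f(x),0)$. After cutting it into triangles, we obtain a dilation surface $S$. The auxiliary vertices introduced by the cutting have zero dilation. A loop that crosses the glued boundary once, through an arc where $f$ has slope $\lambda$, has holonomy $\pm\log\lambda$. Hence $\omega\ne0$.

If $f$ is continuous, then $S$ is a torus. If $f$ is discontinuous and $n\le3$, then $n=3$ and $f$ reverses the cyclic order of the three arcs. In that case all endpoints of the arcs and of their images are identified to a single vertex, and $S$ has genus two. The dilation at this vertex vanishes, because the dilations add up to zero. In both cases Theorem \ref{main} applies.

In the direction $t$, the return map to $\T\times\{0\}$ is $x\mapsto f(x-t)$, which is conjugate by a rotation to $f_{-t}$. Suppose that this direction is Morse--Smale. An orbit that meets a vertex continues along a leaf issuing from it, and it never meets a vertex again. So every orbit of $f_{-t}$ converges to a periodic orbit, and all periodic orbits are hyperbolic. As in the proof of Lemma \ref{MS}, each attracting orbit attracts the right-sided orbit of one of the $n$ endpoints of the arcs. Thus there are at most $n$ attracting orbits. The same count for the inverse map gives at most $n$ repelling ones. \hfill$\square$

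\end{document}
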